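# Zero in the spectrum of Kähler coverings

Claude

*Autonomous unpublished manuscript*

**Contents**

1. Introduction
2. Tools
   - 2.1 Pluripotential tools
   - 2.2 Approximation tools
   - 2.3 Cohomological tools
3. Theorems on the spectrum of Kähler coverings
   - 3.1 Proof of the main theorem
   - 3.2 Applications to differential forms

## 1 Introduction

The following property was studied by Gromov [G1] for aspherical manifolds and by Lott [Lo] in general.

**Definition 1.** A complete Riemannian manifold has *zero in the spectrum* if, in some degree, the Laplacian on $L^2$ differential forms has no bounded inverse.

The zero-in-the-spectrum question asks whether the universal covering of a closed manifold $X$ has this property. The answer is yes in each of the following cases:

- $\pi_1(X)$ is amenable [Br];
- the Euler characteristic of $X$ is nonzero [At];
- $X$ is aspherical and $\pi_1(X)$ satisfies the strong Novikov conjecture (see [Lo] and [Lü, Chapter 12]).

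In general the answer is no. Farber and Weinberger [FW] found counterexamples in every dimension at least six, and Higson, Roe and Schick [HRS] extended their construction to many fundamental groups.

In complex geometry, Gromov [G2] answered the question positively for Kähler hyperbolic manifolds, and Lott [Lo] did so for compact complex surfaces by means of their classification. Here we give a positive answer for all compact Kähler manifolds and all their Galois coverings, with no hypothesis on the dimension or on the group.

The proof rests on two theorems, for which we need some notation. Throughout, $(X,\omega)$ is a compact connected Kähler manifold of dimension $n\ge1$, and $M\to X$ is a connected Galois covering with group $\Gamma$. Objects on $X$ and their pullbacks have the same names. Fix a smoothly bounded domain $U\Subset M$ with $\Gamma U=M$.

A function $v$ on $M$ is called *$\epsilon$-psh* if it is quasi-plurisubharmonic and $i\partial\bar\partial v\ge-\epsilon\omega$. We write $\|\cdot\|$ for the $L^2$ norm on $M$. For a measurable set $A$ and a form $\alpha$ put
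$$
\operatorname{size}(A)=\sum_{\gamma\in\Gamma}\operatorname{vol}(A\cap\gamma U)^{1/(2n)},\qquad
\|\alpha\|_\pm^2=\sum_{\gamma\in\Gamma}\|\alpha\|^2_{L^{s_\pm}(\gamma U)},\qquad
\frac1{s_\pm}=\frac12\mp\frac1{4n}.
$$

The first theorem is a volume estimate. It provides almost plurisubharmonic functions whose sublevel sets have comparable sizes, even when $\Gamma$ is not amenable.

**Theorem 1.** *There is a constant $C$ with the following property. For every $\epsilon>0$ there are a nonempty finite set $F\subset\Gamma$ and a bounded, compactly supported, $\epsilon$-psh function $h\le0$ on $M$ such that $h\le-2$ on $FU$ and*
$$
\operatorname{size}\{h<-b\}\le C\,b^{-(3n+2)}\,|F|\qquad\text{for all }0<b\le1 .
$$

The second theorem says that a spectral gap on $M$ makes such sublevel sets approximately acyclic. Let $E$ be a holomorphic vector bundle on $X$ with a smooth Nakano semipositive Hermitian metric. The trivial line bundle is the main example.

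**Definition 2.** The pair $(M,E)$ has a *gap up to degree $q$* if, for $0\le j\le q$, zero is not in the spectrum of the $\bar\partial$-Laplacian on $E$-valued $L^2$ forms of type $(n,j)$ on $M$.

**Theorem 2.** *Assume that $(M,E)$ has a gap up to degree $q$, and let $0<\theta<1$. Then there are constants $\sigma\in(0,1)$ and $C$, and for each $T\ge2$ a number $\epsilon(T)>0$, with the following property.*

*Let $v:M\to[-2,0]$ be compactly supported and $\epsilon(T)$-psh, and put $\Omega=\{v<-\sigma\}$. Let $\beta$ be an $E$-valued $(n,j)$-form on $\Omega$, with $j\le q$ and $\beta,\bar\partial\beta\in L^2(\Omega)$. Put*
$$
R=\|1_\Omega\,\beta\|+T^4\,\|1_\Omega\,\bar\partial\beta\|_- .
$$
*Then there is an $E$-valued $(n,j-1)$-form $u\in W^{1,2}(M)$, equal to zero if $j=0$, such that*
$$
\|u\|_+\le C\,T^{\theta}R,\qquad \|1_{\{v<-1\}}(\beta-\bar\partial u)\|\le C\,T^{-1/2}R .
$$

Our main result is obtained by covering $M$ with all translates of one sublevel set and descending through the Čech complex of this cover.

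**Theorem 3.** *Let $X$ be a compact connected Kähler manifold of dimension $n$, let $M\to X$ be a connected Galois covering, and let $E$ be Nakano semipositive. If $H^q(X,K_X\otimes E)\ne0$, then for some $j\le q$ zero is in the spectrum of the $\bar\partial$-Laplacian on $E$-valued $L^2$ forms of type $(n,j)$ on $M$.*

Since $H^n(X,K_X)=\mathbb C$, this settles the question for Kähler manifolds.

**Corollary 4.** *Every Galois covering of a compact Kähler manifold of dimension $n$ has zero in the spectrum. More precisely, zero is in the spectrum on $(p,0)$-forms for some $p$, and on forms of degree $n-1$ or $n$.*

The Kähler condition enters the proof of Theorem 3 twice: through Stokes' theorem in the volume estimate, and through the Bochner–Kodaira formula. The action of $\Gamma$ is used to sum over the cover. We therefore leave the following open.

**Question 1.1.** Does every covering of a compact Kähler manifold, Galois or not, have zero in the spectrum?

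Section 2 proves Theorems 1 and 2 and sets up the Čech complex. Section 3 contains the proof of Theorem 3 and its consequences.

## 2 Tools

If $\Gamma$ is finite, Theorem 1 holds with $h=-2$ and $F=\Gamma$, Theorem 3 follows by pulling back a harmonic form, and the proof of Theorem 2 is unchanged. So we assume that $\Gamma$ is infinite.

We write $\gamma f=f\circ\gamma^{-1}$, and similarly for forms. Fix $\xi\in C_c^\infty(U)$ with $\xi\ge0$ and $\sum_\gamma\gamma\xi=1$. The letters $C$ and $c$ denote positive constants which may change from line to line.

### 2.1 Pluripotential tools

We use the calculus of Bedford and Taylor [BT] for bounded plurisubharmonic functions.

**Lemma 2.1.** *For every compact $K\subset M$ and every $\epsilon>0$ there is a smooth, compactly supported, $\epsilon$-psh function $\psi:M\to[-1,0]$ which equals $-1$ on $K$.*

**Proof.** Let $|\gamma|$ be a word length on $\Gamma$. The function $\ell=\sum_\gamma|\gamma|\,\gamma\xi$ is a smooth exhaustion with bounded first and second derivatives. Choose a smooth $\chi:\mathbb R\to[-1,0]$ equal to $-1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Take $\psi=\chi(\ell/L)$ with $L$ large. $\square$

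The support of this function may have volume exponential in $1/\epsilon$. Passing to a relative extremal function, in the sense of [BT] and [GZ], gives a polynomial bound on the integral.

**Lemma 2.2.** *For every $\eta\in(0,1]$ there is a compactly supported $\eta$-psh function $g:M\to[-1,0]$, equal to $-1$ on $U$, such that*
$$
\int_M|g|\,\omega^n\le C\eta^{-n},
$$
*where $C$ does not depend on $\eta$.*

**Proof.** Let $g$ be the supremum of all $\eta$-psh functions which are $\le0$ on $M$ and $\le-1$ on $U$. Since $U$ is open, the upper semicontinuous regularization of $g$ belongs to this family. Hence $g$ is $\eta$-psh. By Lemma 2.1, $g\ge-1$ and $g$ has compact support. Put $\omega_g=\eta\omega+i\partial\bar\partial g$.

The measure $\omega_g^n$ vanishes on the open set $\{g<0\}\setminus\overline U$. Indeed, let $B$ be a small ball in this set. Let $\varphi$ be a potential of $\eta\omega$ near $\overline B$, whose oscillation on $\overline B$ we may assume to be less than $-\max_{\overline B}g$. Replace $g+\varphi$ on $B$ by its balayage, which is at least as large and has zero Monge–Ampère measure in $B$. By the maximum principle, the resulting modification of $g$ is still $\le0$. It therefore belongs to the family and equals $g$.

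By the Chern–Levine–Nirenberg inequality it follows that
$$
\int_M|g|\,\omega_g^n\le\int_{\overline U}\omega_g^n\le C .
$$
For $0\le k<n$ put $\Theta_k=\omega_g^k\wedge(\eta\omega)^{n-k-1}$, a closed positive current. Since $g$ has compact support,
$$
\int_M|g|\,\omega_g\wedge\Theta_k-\int_M|g|\,\eta\omega\wedge\Theta_k
=\int_M i\partial g\wedge\bar\partial g\wedge\Theta_k\ge0 .
$$
Adding these inequalities gives $\eta^n\int|g|\,\omega^n\le\int|g|\,\omega_g^n$. $\square$

**Lemma 2.3.** *Let $1\le P<\infty$, and let $U'$ be a relatively compact neighborhood of $\overline U$. There is $C$ such that for every $\eta\in(0,1]$ and every $\eta$-psh function $g:M\to[-1,0]$:*

*(a) $\|g\|_{L^P(U)}\le C\,(\eta+|\sup_Ug|)$;*

*(b) $\|g\|_{L^P(U)}^{\,n+1}\le C\,\|g\|_{L^1(U')}$.*

**Proof.** The $1$-psh functions $f\le0$ on $M$ with $\sup_Uf\ge-1$ form a bounded subset of $L^P_{\rm loc}$, by the compactness theorem for plurisubharmonic functions. Applying this to $g/(\eta+|\sup_Ug|)$ gives (a).

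For (b), put $m=\|g\|_{L^1(U')}$. Consider a small coordinate ball $B(x,2r)\subset U'$ with $x\in U$. For a suitable $C$, the function $g+C(|z-x|^2-4r^2)$ is plurisubharmonic and nonpositive on it. By scaling, its $L^P$ mean on $B(x,r)$ is bounded by a constant times its $L^1$ mean on $B(x,2r)$.

So the $L^P$ mean of $g$ on $B(x,r)$ is at most $C(r^{-2n}m+r^2)$. Covering $U$ by $O(r^{-2n})$ such balls, we get
$$
\|g\|_{L^P(U)}\le C(r^{-2n}m+r^2).
$$
Take $r=c\,m^{1/(2n+2)}$. $\square$

**Proof of Theorem 1.** Put $N=3n+2$ and $P=2nN$. For small $\eta$, let $g$ be given by Lemma 2.2. No constant below depends on $\eta$. Define
$$
t(\gamma)=\|g\|_{L^P(\gamma U)},\qquad \nu(a)=\#\{\gamma:\ t(\gamma)\ge a\}\quad(a>0).
$$
By Lemmas 2.2 and 2.3(b), $\sum_\gamma t(\gamma)^{n+1}\le C\eta^{-n}$. Hence $\nu(a)\le C\eta^{-n}a^{-n-1}$.

Only finitely many $t(\gamma)$ are nonzero, so $a^{N-1}\nu(a)$ attains its maximum. Fix a maximizing $a$ and put $F=\{\gamma:t(\gamma)\ge a\}$. Since $t(1)=\operatorname{vol}(U)^{1/P}$, we have
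$$
c\le a^{N-1}\nu(a)\le C\eta^{-n}a^{2n}.
$$
Thus $a\ge c\,\eta^{1/2}$, and in particular $\eta/a\to0$ as $\eta\to0$.

For small $\eta$, Lemma 2.3(a) now gives $g\le-c_1a$ on $FU$, with a constant $c_1>0$. Put $h=2g/(c_1a)$. Then $h\le-2$ on $FU$. Moreover $h$ is $C\eta^{1/2}$-psh, hence $\epsilon$-psh for small $\eta$.

By Chebyshev's inequality, for $0<b\le1$,
$$
\operatorname{vol}\big(\{h<-b\}\cap\gamma U\big)^{1/(2n)}\le C\,b^{-N}\min\{1,t(\gamma)/a\}^N .
$$
The choice of $a$ gives $\nu(2^{-i}a)\le2^{i(N-1)}|F|$. Therefore
$$
\operatorname{size}\{h<-b\}\le C\,b^{-N}\sum_{i\ge0}2^{-iN}\nu(2^{-i}a)\le C\,b^{-N}|F| .\qquad\square
$$

### 2.2 Approximation tools

We cut off $\beta$ and correct the error by a weighted $L^2$ estimate. This is the classical method for approximation theorems of Andreotti–Vesentini [AV] and Hörmander [Hö]. The cutoff term needs positivity only in the direction $\partial v$, a device familiar from $L^2$ extension theorems (see for instance [CDM]). The spectral gap will absorb the small negative curvature of the weight.

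The Sobolev and Hölder inequalities on the translates of $U$ give
$$
\|\alpha\|_+\le C\|\alpha\|_{W^{1,2}},\qquad \int_M|\alpha|\,|\alpha'|\le\|\alpha\|_-\,\|\alpha'\|_+ . \tag{1}
$$
Since $M$ is complete and all curvatures are bounded, integration by parts gives
$$
\|\alpha\|_{W^{1,2}}\le C\big(\|\alpha\|+\|\nabla^{0,1}\alpha\|\big),\qquad
\|\alpha\|_{W^{1,2}}\le C\big(\|\alpha\|+\|\bar\partial\alpha\|+\|\bar\partial^*\alpha\|\big). \tag{2}
$$

**Proof of Theorem 2.** Fix a smooth function $\kappa$ on $\mathbb R$ with $\kappa=0$ on $(-\infty,-1]$, $\kappa''>0$ on $(-1,\infty)$, and $\kappa(0)=1$. Choose $\sigma\in(0,1/4)$ such that
$$
\kappa(-2\sigma)\ge1-\theta/2,\qquad\kappa(\sigma)\le1+\theta/2 .
$$
Fix a smooth $\chi:\mathbb R\to[0,1]$ which equals $1$ on $(-\infty,-2\sigma]$ and has support in $(-\infty,-\sigma)$. Let $v$ be $\epsilon$-psh. The constants below do not depend on $T$, $\epsilon$, $v$ or $\beta$.

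*Step 1: regularization.* We construct smooth $2\epsilon$-psh functions $v_i$ on $M$, each constant outside a compact set, with $v\le v_i\le\sigma$ and $v_i\to v$ pointwise.

By Lemma 2.1 there is a smooth, compactly supported, $\epsilon$-psh function $\psi:M\to[-2,0]$ equal to $-2$ on the support of $v$. Thus $\psi\le v$. Let $M'$ be a relatively compact neighborhood of the support of $\psi$.

On a relatively compact open set, a bounded $\epsilon$-psh function is a decreasing limit of smooth $2\epsilon$-psh functions [BK, Theorem 2]. Let $v_i'\downarrow v$ be such a sequence near $\overline{M'}$. By Dini's argument there are positive numbers $\tau_i\to0$ with $v_i'\le\tau_i$ on $\overline{M'}$.

Let $v_i$ be the regularized maximum of $v_i'$ and $\psi+4\tau_i$, with smoothing width $\tau_i$. It equals $4\tau_i$ near $\partial M'$, and we extend it by this constant. For large $i$ these functions have the required properties.

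*Step 2: a weighted estimate.* Fix $i$ and put $\phi=2\log T\cdot\kappa(v_i)$. Let $\|\cdot\|_\phi$ be the $L^2$ norm with weight $e^{-\phi}$, and let $\bar\partial^*_\phi$ be the corresponding adjoint. Then
$$
\|\alpha\|_\phi\le\|\alpha\|\le T^{1+\theta/2}\|\alpha\|_\phi\le T^{3/2}\|\alpha\|_\phi . \tag{3}
$$

The gap in degree $j$ has two consequences:

- every closed $L^2$ form of type $(n,j)$ has a primitive of at most $C$ times its norm, and is zero if $j=0$;
- the range $\mathcal R$ of $\bar\partial$ on $L^2$ forms of type $(n,j)$ is closed, and each $w\in\mathcal R$ equals $\bar\partial\alpha$ for some $\alpha$ with $\|\alpha\|\le C\|w\|$.

Let $w\in\mathcal R$ be in the domain of $\bar\partial_\phi^*$, and put $D=\|\bar\partial^*_\phi w\|_\phi$. Then $\|w\|_\phi^2=\langle\alpha,\bar\partial_\phi^*w\rangle_\phi\le C\|w\|D$. By (3),
$$
\|w\|_\phi\le C\,T^{3/2}D. \tag{4}
$$

The form $w$ is closed and of type $(n,j+1)$. The Bochner–Kodaira formula [Si], which applies to $w$ because $M$ is complete [De, Chapter VIII], reads
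$$
D^2=\|\nabla^{0,1}w\|_\phi^2+\int_M\big\langle[\,i\Theta_E+i\partial\bar\partial\phi,\Lambda\,]w,w\big\rangle e^{-\phi}.
$$
Here $\nabla^{0,1}$ does not depend on $\phi$, and the term containing the curvature $\Theta_E$ is nonnegative. Moreover
$$
i\partial\bar\partial\phi\ge\kappa''(v_i)\,i\partial v_i\wedge\bar\partial v_i-C\epsilon\log T\cdot\omega .
$$
Let $\iota$ be the pointwise adjoint of exterior multiplication by $\bar\partial v_i$. Using (4), we obtain
$$
\|\nabla^{0,1}w\|_\phi^2+\int_M\kappa''(v_i)\,|\iota w|^2e^{-\phi}\le\big(1+C\epsilon\,T^3\log T\big)D^2 .
$$
Choose $\epsilon(T)$ so that the right side is at most $2D^2$ when $\epsilon=\epsilon(T)$. Together with (1)–(4), this gives
$$
\int_M\kappa''(v_i)\,|\iota w|^2e^{-\phi}\le2D^2,\qquad\|w\|_+\le C\,T^3D . \tag{5}
$$

*Step 3: the correction.* The function $\chi(v_i)$ has compact support in $\Omega$, because $v_i\ge v$. Hence
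$$
f=\bar\partial\big(\chi(v_i)\beta\big)=\chi'(v_i)\,\bar\partial v_i\wedge\beta+\chi(v_i)\,\bar\partial\beta
$$
belongs to $\mathcal R$. On the support of $\chi'(v_i)$ we have $\kappa''(v_i)\ge c$ and $e^{-\phi/2}\le T^{-1+\theta/2}$. For $w$ as in Step 2, (1) and (5) give
$$
|\langle f,w\rangle_\phi|\le C\big(T^{-1+\theta/2}\|1_\Omega\beta\|+T^3\|1_\Omega\bar\partial\beta\|_-\big)D
\le C\,T^{-1+\theta/2}R\,\|\bar\partial_\phi^*w\|_\phi .
$$
Neither end of this inequality changes under the $\phi$-orthogonal projection of $w$ to $\mathcal R$. So it holds for every $w$ in the domain of $\bar\partial^*_\phi$. By the Hahn–Banach theorem there is a form $r$ with
$$
\bar\partial r=f,\qquad\|r\|_\phi\le C\,T^{-1+\theta/2}R .
$$

By (3), the closed form $\chi(v_i)\beta-r$ has norm at most $CT^\theta R$. Write it as $\bar\partial u_i$ with $\bar\partial^*u_i=0$, taking $u_i=0$ if $j=0$. The gap and (2) give $\|u_i\|_{W^{1,2}}\le CT^\theta R$.

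On $\{v_i<-1\}$ we have $\phi=0$ and $\beta-\bar\partial u_i=r$. Hence
$$
\|1_{\{v_i<-1\}}(\beta-\bar\partial u_i)\|\le\|r\|_\phi\le C\,T^{-1/2}R .
$$
The indicator functions of $\{v_i<-1\}$ converge pointwise to that of $\{v<-1\}$. A weak limit $u$ of a subsequence of the $u_i$ in $W^{1,2}$ therefore satisfies both estimates of the theorem. $\square$

### 2.3 Cohomological tools

The multiplicity of our covers grows with $|F|$. We compensate by normalizing the norms of cochains.

Let $F\subset\Gamma$ be finite and nonempty. Let $A^0\supset A^1\supset\dots\supset A^{n+1}\supset FU$ be relatively compact open sets with
$$
\operatorname{size}(A^0)\le C_0|F|. \tag{6}
$$
The constants in this subsection may depend on $C_0$, but not otherwise on $F$ or on these sets. For $I=(\gamma_0,\dots,\gamma_k)\in\Gamma^{k+1}$ put $A^l_I=\gamma_0A^l\cap\dots\cap\gamma_kA^l$.

A *$k$-cochain* is a family $\alpha=(\alpha_I)_{I\in\Gamma^{k+1}}$ of locally square integrable $E$-valued forms on $M$ such that $\alpha_{\gamma I}=\gamma\alpha_I$. The coboundary is
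$$
(\delta\alpha)_{\gamma_0\dots\gamma_{k+1}}=\sum_i(-1)^i\alpha_{\gamma_0\dots\widehat{\gamma_i}\dots\gamma_{k+1}} .
$$
We write $\alpha|_l$ for the cochain $(1_{A^l_I}\alpha_I)$. The group $\Gamma$ acts freely on $\Gamma^{k+1}$, and we set
$$
\|\alpha\|^2=|F|^{-k-1}\sum_{I\in\Gamma\backslash\Gamma^{k+1}}\|\alpha_I\|^2 .
$$
The norms $\|\alpha\|_\pm$ are defined in the same way.

**Lemma 2.4.** *For every cochain $\alpha$ and every $l$,*
$$
\|(\delta\alpha)|_l\|\le C\|\alpha\|_+,\qquad\|(\delta\alpha)|_l\|_-\le C\|\alpha\| .
$$

**Proof.** For a single form $\lambda$, Hölder's inequality gives
$$
\sum_\gamma\|1_{\gamma A^0}\lambda\|^2\le\sum_{\gamma,\gamma'}\operatorname{vol}(\gamma A^0\cap\gamma'U)^{1/(2n)}\,\|\lambda\|^2_{L^{s_+}(\gamma'U)}=\operatorname{size}(A^0)\,\|\lambda\|_+^2 .
$$
In the same way, $\sum_\gamma\|1_{\gamma A^0}\lambda\|_-^2\le C\operatorname{size}(A^0)\|\lambda\|^2$.

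Now consider the $i$-th term of $\delta\alpha$. An orbit of $(k+2)$-tuples $I$ is specified by a representative $J$ of the orbit of its $i$-th face, together with the omitted element $\gamma$. Also $A^l_I\subset\gamma A^0$. Apply the two inequalities to $\lambda=\alpha_J$ and sum over $J$. By (6), the factor $\operatorname{size}(A^0)$ is cancelled by the additional factor $|F|^{-1}$ in the norm. $\square$

Next we assemble cochains into forms on $X$, as in Weil's proof of the de Rham theorem ([We]; see also [BoT, §9]). Put
$$
\rho=\frac1{|F|}\sum_{\gamma\in F}\gamma\xi,\qquad\rho_\gamma=\gamma\rho .
$$
Then $\sum_\gamma\rho_\gamma=1$, the support of $\rho_\gamma$ lies in $\gamma FU$, and $|\rho_\gamma|+|d\rho_\gamma|\le C/|F|$. For a $k$-cochain $\alpha$ define
$$
S(\alpha)=\sum_{I\in\Gamma^{k+1}}\rho_{\gamma_0}\,\bar\partial\rho_{\gamma_1}\wedge\dots\wedge\bar\partial\rho_{\gamma_k}\wedge\alpha_I .
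$$
The sum is locally finite and $\Gamma$-invariant, so $S(\alpha)$ is a form on $X$. Note that $S(\alpha)=S(\alpha|_l)$ for every $l$.

**Lemma 2.5.** *We have $\|S(\alpha)\|_{L^2(X)}\le C\|\alpha\|$. If the forms $\alpha_I$ are in $W^{1,2}_{\rm loc}$, then*
$$
\bar\partial S(\alpha)=S(\delta\alpha)+(-1)^kS(\bar\partial\alpha).
$$

**Proof.** A point of $M$ lies in at most $C|F|$ of the sets $\gamma FU$. So at each point at most $C|F|^{k+1}$ terms of $S(\alpha)$ are nonzero, and each is bounded by $C|F|^{-k-1}|\alpha_I|$. By the Cauchy–Schwarz inequality,
$$
|S(\alpha)|^2\le C\,|F|^{-k-1}\sum_{I\in\Gamma^{k+1}}|\alpha_I|^2 .
$$
The integral of the last sum over a fundamental domain is $\sum_{I\in\Gamma\backslash\Gamma^{k+1}}\|\alpha_I\|^2$. This proves the estimate.

Since $\sum\bar\partial\rho_\gamma=0$, only the zeroth face contributes to $S(\delta\alpha)$. Since $\sum\rho_\gamma=1$, we get
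$$
S(\delta\alpha)=\sum_I\bar\partial\rho_{\gamma_0}\wedge\dots\wedge\bar\partial\rho_{\gamma_k}\wedge\alpha_I .
$$
The identity follows from the Leibniz rule. $\square$

## 3 Theorems on the spectrum of Kähler coverings

### 3.1 Proof of the main theorem

**Proof of Theorem 3.** Suppose that $(M,E)$ has a gap up to degree $q$, where $q\le n$. Let $\beta$ be a harmonic $E$-valued $(n,q)$-form on $X$. We show that $\beta=0$.

*Choice of parameters.* Put $\theta=8^{-n}/(4n)$, and let $\sigma$ and $\epsilon(\cdot)$ be given by Theorem 2. Let $T$ be large, and put
$$
T_k=T^{8^{-k}}\quad(0\le k\le n),\qquad\text{so that}\quad T_{k+1}^4=T_k^{1/2}.
$$
Apply Theorem 1 with $\epsilon=\sigma^n\min_k\epsilon(T_k)$ to obtain $h$ and $F$. Put
$$
b_l=\sigma^{n+1-l},\qquad A^l=\{h<-b_l\}\qquad(0\le l\le n+1).
$$
Since $\sigma$ does not depend on $T$, condition (6) holds with $C_0$ independent of $T$. Consequently no constant below depends on $T$.

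For $I\in\Gamma^{k+1}$ with $k\le n$, consider
$$
v_I=\max\Big\{-2,\ \frac{\gamma_0h}{b_{k+1}},\ \dots,\ \frac{\gamma_kh}{b_{k+1}}\Big\}.
$$
This function takes values in $[-2,0]$, has compact support, and is $\epsilon(T_k)$-psh. It satisfies
$$
\{v_I<-\sigma\}=A^k_I,\qquad\{v_I<-1\}=A^{k+1}_I .
$$

*The descent.* For $0\le k\le q$ we construct $k$-cochains $\beta^k$ of type $(n,q-k)$, with components in $W^{1,2}_{\rm loc}$ and with $\delta\beta^k=0$. We start with $\beta^0_\gamma=\beta$.

Given $\beta^k$, choose one tuple $I$ in each $\Gamma$-orbit. Apply Theorem 2 to $T_k$, $v_I$ and the restriction of $\beta^k_I$ to $A_I^k$. This gives a form $u^k_I$. It is zero when $A_I^k$ is empty, which is the case for all but finitely many orbits. Extend these forms equivariantly to a cochain $u^k$, and put
$$
e^k=(\beta^k-\bar\partial u^k)|_{k+1},\qquad\beta^{k+1}=\delta u^k .
$$
Since $\beta^q$ has type $(n,0)$, we have $u^q=0$ and $\beta^{q+1}=0$.

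*Estimates.* Put
$$
R_k=\|\beta^k|_k\|+T_k^4\,\|(\bar\partial\beta^k)|_k\|_- .
$$
The form $\beta$ is bounded and closed, and $\operatorname{vol}(A^0)\le C\operatorname{size}(A^0)\le C|F|$. Hence $R_0\le C$. Squaring and summing the estimates of Theorem 2 gives
$$
\|u^k\|_+\le C\,T^\theta R_k,\qquad\|e^k\|\le C\,T_k^{-1/2}R_k . \tag{7}
$$

Let $k<q$. Since $\delta\beta^k=0$, we have
$$
(\bar\partial\beta^{k+1})|_{k+1}=\big(\delta(\bar\partial u^k-\beta^k)\big)|_{k+1}=-(\delta e^k)|_{k+1}.
$$
Lemma 2.4, (7) and the relation $T_{k+1}^4=T_k^{1/2}$ now give
$$
R_{k+1}\le C\|u^k\|_++C\,T_{k+1}^4\|e^k\|\le C\,T^\theta R_k .
$$
Thus $R_k\le CT^{n\theta}$ for all $k\le q$. By (7) and the choice of $\theta$,
$$
\|e^k\|\le C\,T^{\,n\theta-8^{-n}/2}=C\,T^{-8^{-n}/4}. \tag{8}
$$

*Conclusion.* By Lemma 2.5,
$$
S(\beta^k)=S(e^k)+S(\bar\partial u^k)=S(e^k)+(-1)^k\big(\bar\partial S(u^k)-S(\beta^{k+1})\big).
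$$
Since $S(\beta^0)=\beta$ and $\beta^{q+1}=0$, it follows that
$$
\beta=\sum_{k=0}^q\pm S(e^k)+\bar\partial\zeta
$$
for some form $\zeta\in W^{1,2}(X)$. The harmonic form $\beta$ is orthogonal to $\bar\partial\zeta$. By Lemma 2.5 and (8),
$$
\|\beta\|_{L^2(X)}\le\sum_{k=0}^q\|S(e^k)\|_{L^2(X)}\le C\,T^{-8^{-n}/4}.
$$
Letting $T\to\infty$ gives $\beta=0$. Hence $H^q(X,K_X\otimes E)=0$. $\square$

### 3.2 Applications to differential forms

We now take $E$ to be trivial. On $M$ the Hodge Laplacian is twice the $\bar\partial$-Laplacian, and it commutes with multiplication by $\omega$. Multiplication by $\omega^j$ is a bounded isomorphism from $(n-j,0)$-forms to $(n,j)$-forms. So the spectra on these two spaces coincide.

**Proposition 3.1.** *If $X$ has a nonzero holomorphic $p$-form, then zero is in the spectrum on $(p',0)$-forms on $M$ for some $p'\ge p$.*

**Proof.** By the hard Lefschetz theorem, $H^{n-p}(X,K_X)\ne0$. Theorem 3 puts zero in the spectrum on $(n,j)$-forms for some $j\le n-p$. Take $p'=n-j$. $\square$

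**Proof of Corollary 4.** Apply Proposition 3.1 to the constant function $1$. This puts zero in the spectrum on $(p,0)$-forms for some $p\le n$.

On forms of degree $d\le n-1$, multiplication by $\omega$ is bounded above and below. So if zero is in the spectrum in degree $d$, it is also in the spectrum in degree $d+2$. Starting from $d=p$, we reach $n-1$ or $n$. $\square$

**Remark 3.2.** One cannot always take the degree to be $n$, as $X=M=\mathbb P^1$ shows. Nor need zero be an eigenvalue, as the universal covering of a complex torus shows.

Whether the universal covering of a closed manifold has zero in the spectrum depends only on the homotopy type of the manifold ([GS], [Lo]). Corollary 4 is therefore a topological restriction.

**Corollary 3.3.** *A closed manifold whose universal covering does not have zero in the spectrum is not homotopy equivalent to a compact Kähler manifold. This applies to all the manifolds constructed in [FW] and [HRS], whatever their fundamental group.*

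Finally, spectral gaps below the top degree force the existence of holomorphic forms. For Kähler hyperbolic manifolds, Gromov [G2] proved both the gaps and the conclusion below, using a bounded primitive of $\omega$.

**Corollary 3.4.** *Suppose that, for every $p<n$, zero is not in the spectrum on $(p,0)$-forms on $M$. Then $M$ carries a nonzero $L^2$ holomorphic $n$-form, and $\chi(X,K_X)>0$.*

**Proof.** By Corollary 4, zero is in the spectrum on $(n,0)$-forms. The nonzero part of this spectrum is contained in the spectrum on $(n,1)$-forms. The latter equals the spectrum on $(n-1,0)$-forms, so it is bounded away from zero. Hence zero is an isolated point of the spectrum on $(n,0)$-forms, and thus an eigenvalue. Its eigenforms are holomorphic.

By hypothesis there are no nonzero $L^2$ harmonic $(n,j)$-forms with $j>0$. Atiyah's index theorem [At] then identifies $\chi(X,K_X)$ with the $\Gamma$-dimension of the space of $L^2$ holomorphic $n$-forms, which is positive. $\square$
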